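\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=27mm]{geometry}

\newtheorem{theo}{Theorem}[subsection]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{Thm}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{ex}[theo]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\tW}{\widetilde{W}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Adm}{Adm}
\DeclareMathOperator{\key}{key}
\DeclareMathOperator{\at}{at}

\title[A gallery model for the discrete series]{A gallery model for the $K$-types of the discrete series}
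\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a cancellation-free form of Blattner's formula, valid for every discrete series representation of a connected linear semisimple Lie group. The multiplicity of a $K$-type is the number of certain galleries, whose steps are governed by a parity rule in rank one. The model is uniform in the group and in the chamber. It comes from the limit at $v=\infty$ of a module over the affine Hecke algebra, and from a multiplicity-free expansion of Blattner's partition function into Demazure atoms.
\end{abstract}

\maketitle

\section{Introduction}
The weight multiplicities of a finite-dimensional representation of a semisimple group have two kinds of descriptions. Kostant's formula writes them as alternating sums of values of a partition function. Young tableaux in type A, and paths or galleries in general \cite{Li94,GL05}, write them as cardinalities. For a discrete series representation, the part of the weights is played by the types of a maximal compact subgroup. Here the alternating sum is classical, but a general description of the second kind has been missing.

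To be precise, let $G$ be a simply connected complex semisimple group, with maximal torus $T$, weight lattice $X$, Weyl group $W$ and positive roots $\Phi^+$. Take $x\in T$ with $x^2$ central, and set $K:=Z_G(x)$. Let $\Phi_n^+$ be the set of $\alpha\in\Phi^+$ with $\alpha(x)=-1$, and let $\rho,\rho_n$ be the half sums of $\Phi^+,\Phi_n^+$. For each regular dominant $y\in X$, the real form of $G$ with Cartan involution $\Ad x$ has a discrete series representation $\pi(x,y)$ with Harish-Chandra parameter $y$. All discrete series of connected linear semisimple groups arise in this way. Blattner's formula, proved by Hecht and Schmid \cite{HS75}, reads
\begin{equation}\label{Blattner}
\pi(x,y)|_K=\chi_x\Big(e^{y-\rho+2\rho_n}\prod_{\alpha\in\Phi_n^+}\frac1{1-e^\alpha}\Big).
\end{equation}
Here $\chi_x$ is the linear map which sends $e^\mu$ to the value at $\mu$ of Weyl's character formula for $K$. This value is zero or an irreducible character up to sign, and the signs produce large cancellations.

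In this paper we remove them. We work with \emph{parameters}, which are pairs of a $K$-orbit on the flag variety and a class of weights. A \emph{gallery} is a sequence of parameters which follows a reduced word in the extended affine Weyl group, by the local moves listed in Definition \ref{steps}. It has an integer \emph{degree}. The \emph{final} parameters $b$ label the irreducible $K$-modules $\tau(b)$ through the explicit formula \eqref{label}. Lastly, a parity test (Definition \ref{admissible}) singles out a set $\Adm(x)\subset X$ of \emph{admissible} weights. For $\eta\in X$, write $\eta=w_\eta\eta^+$ with $\eta^+$ dominant and $w_\eta\in W$ of minimal length, and fix a reduced word for the translation $t_{\eta^+}$.

\begin{Thm}\label{main}
Let $y$ be regular dominant and let $b$ be a final parameter for $K$. The multiplicity of $\tau(b)$ in $\pi(x,y)$ is the number of pairs $(\eta,\mathbf p)$, where $\eta\in\Adm(x)$ and $\mathbf p$ is a gallery of type $t_{\eta^+}$ and degree $\ell(w_\eta)$ from $w_\eta^{-1}(x,y)$ to $b$.
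\end{Thm}

We now compare this with earlier results. Positive formulas are known for special chambers. For the holomorphic discrete series, one combines Schmid's decomposition \cite{Sc69} with a tensor product rule. For the quaternionic discrete series, Gross and Wallach \cite{GW96} expressed the $K$-types through symmetric powers. Willenbring and Zuckerman \cite{WZ07} found a generating function for \eqref{Blattner} and deduced positivity statements in certain cases. For a general chamber, Paradan \cite{Pa03} identified the multiplicities with indices on reduced spaces, and Vogan \cite{Vo07} gave an algorithm; neither is a counting rule. To our knowledge, Theorem \ref{main} is the first cancellation-free combinatorial rule which covers all discrete series.

Our model has a parallel in Watanabe's work \cite{Wa21} on $SO_n\subset GL_n$. He uses a $q$-deformation in which the representations of the subgroup form only a module over those of the large group, and sets $q=\infty$. What survives in rank one is a parity rule, and multiplicities become numbers of oscillating tableaux. We take a similar limit, with the affine Hecke algebra in place of the quantum group. In rank one we recover his parity rule (Example \ref{parity}), although our proofs do not depend on his theorems.

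Several ingredients have known sources. Our Hecke module is an affine form of the module of Lusztig and Vogan \cite{LV83}. Related affine Hecke actions appear in the works of Chen and Yi \cite{CY23} and of Davis and Mason-Brown \cite{DM25}. Chen \cite{Ch26a,Ch26b} relates $K$-types to sheaves on loop symmetric spaces, and we expect the auxiliary Theorem \ref{dictionary} to be a numerical counterpart of that relation. The labelling of $K$-types by final parameters is Vogan's \cite{Vo81,Vo07}. Counting galleries of top degree goes back to \cite{GL05,Ra06}. The varieties in Subsection \ref{expansion} are those of \cite{BE94,Br01}, and the identity proved there is in the spirit of Lascoux's nonsymmetric Cauchy formula \cite{La03}.

Section \ref{Combinatorics} introduces parameters, galleries and admissible weights. Section \ref{Interpretation} constructs the Hecke module and identifies its limit with the representation ring of $K$. Section \ref{Formula} expands the product in \eqref{Blattner} into Demazure atoms and proves Theorem \ref{main}.

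\subsection*{Notation}
\begin{itemize}
\item $R(H)$: the representation ring of a reductive group $H$, tensored with $\Q$.
\item $V(\lambda)$, $\chi_\lambda$: the irreducible $G$-module of highest weight $\lambda$ and its character.
\item $\Pi$: the set of simple roots; $N:=|\Phi^+|$; $w_0$: the longest element of $W$.
\item For $J\subset\Pi$, $L_J$ is the standard Levi subgroup, with roots $\Phi_J$, half sum of positive roots $\rho_J$ and longest element $w_J$.
\end{itemize}

\section{Combinatorics}\label{Combinatorics}
This section contains the definitions needed for Theorem \ref{main} and two lemmas on degrees. For the sake of induction, in Sections \ref{Combinatorics} and \ref{Interpretation} we allow $G$ to be connected reductive with simply connected derived group.

\subsection{Alcoves}
An affine root is a function $\beta=\alpha^\vee+n$ on $X_\R$, with $\alpha\in\Phi$ and $n\in\Z$. We call $\alpha$ its root part, and write $s_\beta\in\tW:=X\rtimes W$ for the reflection in $\beta=0$. Our base alcove is the antidominant one:
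$$A:=\{p\in X_\R\mid -1<\alpha^\vee(p)<0\text{ for all }\alpha\in\Phi^+\}.$$
Let $\Omega\subset\tW$ be its stabilizer and $S$ the set of reflections in its walls. For $s\in S$, let $\beta_s$ be the corresponding affine root which is positive on $A$. If $s\in S_0:=S\cap W$, then $\beta_s=-\alpha^\vee$ with $\alpha\in\Pi$.

A word is a sequence in $S\cup\Omega$, read from right to left. It is reduced if the number of its letters in $S$ is the length of its product. For dominant $\lambda$, the longest element of $Wt_\lambda W$ is $n_\lambda:=t_\lambda w_0$, and $\ell(n_\lambda)=\ell(t_\lambda)+N$.

\subsection{Parameters}
We consider elements $x\in N_G(T)$ with $x^2\in Z(G)$, up to conjugation by $T$. The group $W$ acts on these classes by conjugation, written $x\mapsto wx$. The group $K_x:=Z_G(x)$ is connected, and its orbits on the flag variety correspond to the classes which are $G$-conjugate to $x$. Let $\theta=\theta_x\in W$ be the image of $x$. A root $\alpha$ is real if $\theta\alpha=-\alpha$, imaginary if $\theta\alpha=\alpha$, and complex otherwise. An imaginary root is compact if $x$ acts trivially on its root space, and noncompact otherwise.

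We need the following standard facts on Cayley transforms; see \cite[\S14]{AdC09}, \cite[\S8.3]{Vo81} and \cite[Proposition 6.72]{Kn02}.
\begin{enumerate}
\item[(C1)] If $\alpha$ is real or compact, then $s_\alpha x=x$.
\item[(C2)] If $\alpha$ is noncompact, the conjugates of $x$ in $N_G(T)$ under the root subgroup $SL_2$ of $\alpha$ form the classes $x$, $s_\alpha x$ and one more class $c_\alpha x$, with image $\theta'=s_\alpha\theta$. Each class for which $\alpha$ is real is $c_\alpha x$ for a unique set $\{x,s_\alpha x\}$. We have $s_\alpha x=x$ if and only if $\alpha\notin(1-\theta')X$.
\item[(C3)] The imaginary roots of $c_\alpha x$ are the imaginary roots $\kappa\perp\alpha$ of $x$. Such a root changes between compact and noncompact if and only if $\kappa+\alpha\in\Phi$.
\end{enumerate}

\begin{defi}
A \emph{parameter} is a pair $a=(x,\gamma)$, with $x$ as above and
$$\gamma\in(\rho_r(x)+X)/(1-\theta)X,$$
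where $\rho_r(x)$ is the half sum of the positive real roots. We set $y_a:=\frac12(1+\theta)\gamma$ and define an affine involution of $X_\R$ by $\sigma_a(p):=2y_a-\theta p$.
\end{defi}

The group $\tW$ acts on parameters by $t_\lambda w(x,\gamma):=(wx,\lambda+w\gamma)$, and $\sigma_{ga}=g\sigma_ag^{-1}$. Since $2y_a\in X$, the map $\sigma_a$ permutes the alcoves. For an affine root $\beta$, the value $\beta(\gamma)$ is a well-defined integer if its root part is imaginary, and an integer modulo $2$ if its root part is real.

Suppose that the root part $\alpha$ of $\beta$ is noncompact for $a=(x,\gamma)$ and that $\beta(\gamma)=0$. With $\theta'=s_\alpha\theta$, set
$$\Lambda:=(1-\theta)X+\Z\alpha=(1-\theta')X+\Z\alpha.$$
The real roots of $c_\alpha x$ are those of $x$, the roots $\pm\alpha$, and some quadruples $\{\pm\kappa,\pm s_\alpha\kappa\}$. Choose one $\kappa$ in each quadruple and set $\zeta:=\frac12\alpha+\frac12\sum(\kappa+s_\alpha\kappa)$. Modulo $\Lambda$, this does not depend on the choices. We call $a$ and $b=(c_\alpha x,\gamma')$ \emph{$\beta$-partners} if $\gamma'\in\gamma+\zeta+\Lambda$. This notion is $\tW$-equivariant.

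\begin{lem}\label{partners}
In this situation $\beta(\gamma')$ is odd and $\sigma_b=s_\beta\sigma_a=\sigma_as_\beta$. The $\beta$-partners of $a$ are $b,s_\beta b$, those of $b$ are $a,s_\beta a$, and $\{a,s_\beta a,b,s_\beta b\}$ has exactly three elements. Every parameter for which $\alpha$ is real and $\beta$ is odd has a $\beta$-partner.
\end{lem}

\begin{proof}
We have $\alpha^\vee(\zeta)=1$, $\alpha^\vee(\Lambda)=2\Z$ and $\Lambda\cap\ker\alpha^\vee=(1-\theta)X$. So $\beta(\gamma')$ is odd, and each $\gamma'$ with $\beta(\gamma')$ odd comes from exactly one $\gamma$. The involutions $\sigma_b$ and $s_\beta\sigma_a$ fix $\gamma$ and have the same linear part. Finally, $s_\beta a=(s_\alpha x,\gamma)$ and $s_\beta b=(c_\alpha x,\gamma'+\alpha)$, so the rest follows from (C2).
\end{proof}

\subsection{Galleries}
Let $a=(x,\gamma)$ be a parameter, let $s\in S$, and let $\alpha$ be the root part of $\beta=\beta_s$. There are three cases.
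\begin{itemize}
\item $\beta\circ\sigma_a=\beta$, that is, $\alpha$ is real. We call $s$ \emph{even} or \emph{odd} at $a$, according to $\beta(\gamma)$.
\item $\beta\circ\sigma_a=-\beta$, that is, $\alpha$ is imaginary and $\beta(\gamma)=0$. We call $s$ \emph{compact} or \emph{noncompact} at $a$, according to $\alpha$.
\item Otherwise, $s$ is an \emph{ascent} at $a$ if $\beta>0$ on $\sigma_aA$, and a \emph{descent} if $\beta<0$ on $\sigma_aA$.
\end{itemize}
An ascent at $a$ is a descent at $sa$, and conversely. If $s$ is even or compact, then $sa=a$.

\begin{defi}\label{steps}
The \emph{$s$-steps} from $a$, and their weights in $\Z[v^{\pm1}]$, are given by the following table. An empty entry means that there is no such step.
$$
\begin{array}{l|c|c|c}
s\text{ at }a&\text{crossing to }sa&\text{fold, staying at }a&\text{Cayley step to a $\beta_s$-partner}\\ \hline
\text{ascent}&1&&\\
\text{descent}&1&v-v^{-1}&\\
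\text{even}&v&&\\
\text{odd}&v^{-1}&&1\\
\text{compact}&-v^{-1}&&\\
\text{noncompact}&-v^{-1}&v-v^{-1}&1-v^{-2}
\end{array}
$$
For $\pi\in\Omega$ there is one $\pi$-step, to $\pi a$, of weight $1$. A \emph{walk} whose type is a given word is a sequence of consecutive steps, one for each letter. Its weight is the product of their weights, and its \emph{degree} is the degree in $v$ of its weight. A \emph{gallery} is a walk without negative crossings, that is, without steps of weight $-v^{-1}$.
\end{defi}

Thus the degree of a gallery is the number of folds, plus the number of even crossings, minus the number of odd crossings. Its weight has leading coefficient $1$.

\begin{defi}
A parameter is \emph{final} if each $s\in S_0$ is a descent, even or noncompact at it. Equivalently, each $s\in S_0$ admits a step of degree $1$ which stays at it.
\end{defi}

\begin{lem}\label{final}
Let $a$ be final and let $J$ be its set of real simple roots. Then $y_a$ is dominant and $\theta=w_J$.
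\end{lem}

\begin{proof}
For $\alpha\in\Pi$ we have $-\alpha^\vee\circ\sigma_a=-\alpha^\vee(2y_a)+\theta\alpha^\vee$. Hence $\alpha^\vee(y_a)\ge0$, and in case of equality either $\alpha\in J$ or $\theta\alpha>0$. As $\theta y_a=y_a$, it follows that $\theta$ maps $\Pi\setminus J$ into $\Phi^+\setminus\Phi_J$. So $w_J\theta$ preserves $\Phi^+$.
\end{proof}

Fix $\varrho\in X$ with $\alpha^\vee(\varrho)=1$ for all $\alpha\in\Pi$. We use the same $\varrho$ for Levi subgroups; if $G$ is semisimple, then $\varrho=\rho$. For a final parameter $a=(x,\gamma)$, choose $x'\in T$ conjugate to $x$ under $L_J$, and set
\begin{equation}\label{label}
\mu(a):=y_a+\rho_J-\varrho+\sum_{\alpha\in\Phi^+\setminus\Phi_J,\ \alpha(x')=-1}\alpha,\qquad \tau(a):=\chi_{x'}(e^{\mu(a)}).
\end{equation}
The element $\gamma+\rho_J-\varrho\in X$ is even on the coroots of $J$. Subtracting an element of $(1-\theta)X$, we can make it vanish on them, and it then equals $y_a+\rho_J-\varrho$. So the latter is a character of $L_J$, and $\mu(a)\in X$. Conjugation identifies $R(K_{x'})$ canonically with $R(K_x)$. The element $\tau(a)\in R(K_x)$ does not depend on $x'$, since it is induced from the intersection of $K_x$ with the standard parabolic subgroup of type $J$.

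\subsection{Degrees of walks}

\begin{lem}\label{bounded}
The degrees of all walks of reduced type are bounded above by a constant. If $\sigma_a$ is the identity at both ends of such a walk, then it has no folds or Cayley steps.
\end{lem}

\begin{proof}
For alcoves $A',A''$, a coroot $\kappa$ and a regular vector $\xi$, set
$$n_\kappa:=\lfloor\kappa(A'')\rfloor-\lfloor\kappa(A')\rfloor,\qquad g(A',A'';\xi):=\sum_{\kappa(\xi)>0}\sgn n_\kappa.$$
The function $g$ is $\tW$-invariant and $|g|\le N$. Let $w$ be the product of the word, and choose a regular $\xi=p-p'$ with $p\in A$ and $p'\in w^{-1}A$. As each letter is read, apply its linear part to $\xi$. Because the word is reduced, $\alpha^\vee(\xi)>0$ whenever a letter $s$ with root part $\alpha$ is about to be read. We follow the number $g(A,\sigma A;\xi)$, where $\sigma$ belongs to the current parameter.

A crossing changes it to $g(sA,\sigma sA;\xi)$. For a pair of the form $(A',\sigma A')$ we have $n_{\theta\kappa}=n_\kappa$, so the terms with $(\theta\kappa)(\xi)<0$ sum to zero. Each remaining $n_\kappa$ grows by $\delta_{\kappa,\alpha^\vee}+\delta_{\theta\kappa,\alpha^\vee}$. Hence $g$ does not decrease.

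A Cayley step changes it to $g(sA,\sigma A;\xi)$. Only $n_{\alpha^\vee}$ changes, from $-1$ to $0$ or from $0$ to $1$. Hence $g$ increases.

A fold changes it to $g(A,\sigma A;s_\alpha\xi)$. The difference is $-2\sum\sgn n_\kappa$, over the $\kappa$ with $\kappa(\xi)>0>(s_\alpha\kappa)(\xi)$. This set is stable under $\kappa\mapsto-s_\alpha\kappa$. It contains $\alpha^\vee$, and $n_{\alpha^\vee}<0$ because $\beta_s<0$ on $\sigma A$. For any other $\kappa$ in it, write $s_\alpha\kappa=\kappa-c\alpha^\vee$, with $c>0$. Let $\kappa_+\in\kappa+\Z$ take values in $(0,1)$ on $A$. So does $\kappa_+\circ s=\kappa_+-c\beta_s$, and evaluation on $\sigma A$ gives $n_{s_\alpha\kappa}\ge n_\kappa$. Thus $\sgn n_\kappa+\sgn n_{-s_\alpha\kappa}\le0$, and $g$ increases.

This proves the second assertion and shows that there are at most $2N$ folds and Cayley steps. During a run of crossings, the walls parallel to a given real root are met in consecutive order, so they are alternately even and odd. Hence the run has degree at most $N$.
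\end{proof}

\begin{lem}\label{lifting}
For each walk with $m$ negative crossings, there is a gallery of the same type whose degree is larger by $2m$.
\end{lem}

The gallery may belong to another conjugacy class of $x$.

\begin{proof}
Call two parameters similar if they have the same $\theta$ and $\gamma$. The imaginary roots $\alpha$ with $\alpha^\vee-\alpha^\vee(\gamma)>0$ on $A$ form a positive system $\Psi^+(a)$ of the imaginary roots. Call $a$ generic if all simple roots of $\Psi^+(a)$ are noncompact.

\emph{Each similarity class contains a generic parameter, unique up to multiplying $x$ by $Z(G)$.} Choose a base $\Pi'$ of $\Phi$ which contains the base $I$ of $\Psi^+$ and for which $-\theta$ permutes the positive roots outside $\Psi^+$. Let $\rho^\vee$ be its half sum of positive coroots, and $\dot\theta$ the Tits lift of $\theta$ for a pinning of $\Pi'$. Then $\dot\theta$ fixes the root vectors of $I$ and $\dot\theta^2=\exp(\pi i(\rho^\vee-\theta\rho^\vee))$; see \cite[\S9.3]{Sp98}. So $x=\exp(\pi i\rho^\vee)\dot\theta$ gives a generic parameter. If $tx$ gives another, then $t\in T$ is killed by $I$ and by $(1+\theta)\Z\Phi$. These generate $(\Z\Phi)^\theta$, because $-\theta$ permutes the basis $\Pi'\setminus I$ of $\Z\Phi/\Z I$. Hence $t\in Z(G)\cdot(1-\theta)T$, which proves uniqueness.

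\emph{If $a$ is generic and $s$ is noncompact at $a$, then its $\beta_s$-partners are generic.} The root part $\alpha$ of $\beta_s$ is simple in $\Psi^+$, and the new positive system is $\Psi^+\cap\alpha^\perp$. Let $\kappa$ belong to it. Modulo $2$, its heights in the two systems differ by $\sum\eta^\vee(\kappa)$, with one $\eta$ from each imaginary quadruple $\{\pm\eta,\pm s_\alpha\eta\}$. The reflection $s_\kappa$ permutes the quadruples, so only those in the plane of $\alpha$ and $\kappa$ matter. In types $A_1\times A_1$, $B_2$ and $G_2$, the sum is odd exactly when $\alpha+\kappa$ is a root. Now apply (C3).

We lift the walk step by step, starting at a generic parameter similar to its origin. At a generic parameter no $s\in S$ is compact. So each negative crossing, which does not change the similarity class, can be replaced by a fold. Other crossings, folds and $\Omega$-steps preserve genericity, and we have just treated Cayley steps at a noncompact $s$. For a Cayley step from $b$ to $a$ at an odd $s$, let $b'$ be the current lift of $b$, and take a generic $a'$ similar to $a$. It has a generic partner similar to $b$, which differs from $b'$ by a central element. Multiplying $a'$ by this element gives the required partner of $b'$.
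\end{proof}

\subsection{Admissible weights}
\begin{defi}\label{admissible}
Let $x\in T$ with $x^2$ central, and let $\eta\in X$. Write
$$-\eta=s_{\alpha_1}\cdots s_{\alpha_k}\nu$$
with $\nu$ dominant, $\alpha_j\in\Pi$ and $k$ minimal. Set $(x_0,\Gamma_0):=(x,\{0\})$. With $\alpha=\alpha_j$ and $\theta=\theta_{x_{j-1}}$, define
$$
(x_j,\Gamma_j):=\begin{cases}
(c_\alpha x_{j-1},\ \Gamma_{j-1}+\Z\alpha)&\text{if $\alpha$ is noncompact},\\
(s_\alpha x_{j-1},\ s_\alpha\Gamma_{j-1})&\text{if $\alpha$ is complex and }\theta\alpha>0,\\
(x_{j-1},\ \{\lambda\in\Gamma_{j-1}\mid\alpha^\vee(\lambda)\text{ is even}\})&\text{if $\alpha$ is real},\\
(x_{j-1},\ \Gamma_{j-1})&\text{otherwise}.
\end{cases}
$$
We say that $\eta$ is \emph{admissible}, and write $\eta\in\Adm(x)$, if $\nu\in\Gamma_k$.
\end{defi}

By induction, $(1-\theta_{x_j})X\subset\Gamma_j\subset X^{-\theta_{x_j}}$. Lemma \ref{invariants} will show that admissibility does not depend on the chosen expression.

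\subsection{Low rank examples}
\begin{ex}\label{SL2}
Let $G=SL_2$ and $X=\Z$. Then $S_0=\{s\}$ with $s(p)=-p$, and $\Omega=\{1,\pi\}$ with $\pi(p)=-1-p$. We list the galleries of type $n_1=s\pi s$ and degree $1$ between final parameters.

Consider first the class of $x_\pm=\pm\operatorname{diag}(i,-i)$. The parameters are $(x_\pm,n)$ for $n\in\Z$, and two parameters $b_0,b_1$ with $\theta=-1$, indexed by $\gamma\in\Z/2$. The final ones are $b_0$ and the $(x_\pm,n)$ with $n\ge0$. Under $\tau$ they give the characters $0$ and $\pm(n+1)$ of $K=T$. The galleries are
\begin{align*}
&(x_\pm,n)\to(x_\pm,n)\to(x_\mp,-1-n)\to(x_\pm,n+1),\\
&(x_\pm,n)\to(x_\mp,-n)\to(x_\pm,n-1)\to(x_\pm,n-1)\qquad(n\ge1),\\
&(x_\pm,0)\to b_1\to b_0\to b_0,\qquad b_0\to b_0\to b_1\to(x_\pm,0).
\end{align*}
If $x$ is central, the final parameters are the $(x,n)$ with $n\ge1$, and $\tau(x,n)=\chi_{n-1}$. Only the first two kinds of galleries occur, the second for $n\ge2$. In both cases the list describes multiplication by $\chi_1$ on $R(K)$.
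\end{ex}

\begin{ex}\label{parity}
A gallery of type $n_k=(s\pi)^ks$ from $b_0$ meets even and odd walls alternately, until it takes one of the two Cayley steps at an odd wall. So the galleries of degree $1$ come in pairs, ending at the characters $\pm k,\pm(k-2),\dots$. If $k$ is even, there is one more, ending at $0$. This is the pairing of a crystal string of length $k$ by the parity rule of \cite{Wa21}.
\end{ex}

\begin{ex}\label{SL3}
Let $G=SL_3$ and $\phi=\alpha_1+\alpha_2$. If both simple roots are noncompact, the admissible weights are $k\phi$, $k\alpha_1$ and $k\alpha_2$ for $k\ge0$. If only $\alpha_2$ is noncompact, they are $k\phi$ and $k\alpha_2$. For instance, $-k\alpha_2=s_2s_1(k\phi)$ gives $\Gamma_1=\Z\alpha_2$ and $\Gamma_2=\Z\phi$.
\end{ex}

\section{Representation theoretic interpretation}\label{Interpretation}
We now show that walks compute the action of the affine Hecke algebra on a module, and that galleries of top degree compute in $R(K)$.

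\subsection{A module over the affine Hecke algebra}
Let $\cH$ be the Hecke algebra of $\tW$ over $\Q(v)$, with standard basis $H_w$ and relations $(H_s-v)(H_s+v^{-1})=0$. Let $\cM$ be the $\Q(v)$-vector space with the parameters as a basis. For $r\in S\cup\Omega$, define $H_ra$ to be the sum of the ends of the $r$-steps from $a$, multiplied by their weights.

\begin{prop}
These operators make $\cM$ an $\cH$-module.
\end{prop}

\begin{proof}
The relations involving $\Omega$ hold by equivariance. The quadratic relation is a computation on at most three parameters, by Lemma \ref{partners}. Let $s,t\in S$ generate a finite dihedral group $W'$, with system of affine roots $\Sigma$. Choose $p\in\ol A$ at which exactly the roots of $\Sigma$ vanish.

\emph{Reduction.} The point $\sigma_a(p)$ depends $W'$-equivariantly on $a$, and Cayley steps for $s$ and $t$ do not change it. If $r\in\{s,t\}$ and $\beta_r(\sigma_ap)\ne0$, then $r$ is an ascent or a descent according to the sign of this number. If the only roots of $\Sigma$ which vanish at $\sigma_ap$ are $\pm\beta_r$, then $\beta_r\circ\sigma_a=\pm\beta_r$.

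Let $z$ satisfy $\beta_s(z),\beta_t(z)\ge0$, with not both zero, and let $\cM_z$ be spanned by the $a$ with $\sigma_ap=z$. It is a module over the Hecke algebra of the stabilizer of $z$ in $W'$, which has rank at most one. By the remarks above, $H_s$ and $H_t$ act on $\sum_{w\in W'}w\cM_z$ by the formulas of the induced module. It remains to treat the parameters for which $\sigma_a$ preserves $\Sigma$. On them, $H_s$ and $H_t$ depend only on $\beta_s$ and $\beta_t$. Let $\Psi$ be the set of coroots in the plane spanned by the linear parts of $\Sigma$.

\emph{Case 1: all of $\Psi$ is integral at $p$.} After applying an element of $\tW$, we may assume $s,t\in S_0$. Let $L$ be the corresponding Levi subgroup. Then $x$ normalizes $L$, and $y_a$ is orthogonal to its coroots. Write $L=L_1Z_1$, where $Z_1$ is the identity component of $Z(L)^\theta$ and $L_1$ is generated by the derived group and the largest central torus inverted by $\theta$. Then $L^x=L_1^xZ_1$. Regard $\gamma-\rho_r(x)$ as a character of $T^\theta$. The steps do not change its restriction to $Z_1$, which we fix. Its restriction to $T^\theta\cap L_1$ has zero differential. So $a$ is determined by an $L_1^x$-orbit on the flag variety of $L_1$ with an equivariant local system, which we denote by $[a]$.

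By \cite[Proposition 1.7 and Lemma 3.5]{LV83}, the braid relation holds for the operators
$$
T_r[a]=\begin{cases}
(v^2-1)[a]+v^2[ra]&\text{(ascent)},\\
[ra]&\text{(descent)},\\
-[a]&\text{(even)},\\
(v^2-1)[a]-[ra]+(v^2-1)\sum[b]&\text{(odd)},\\
v^2[a]&\text{(compact)},\\
[ra]+\sum[b]&\text{(noncompact)},
\end{cases}
$$
where $b$ runs over the partners of $a$. Note that our descents are the complex roots which raise the dimension $l(a)$ of the orbit. Put $a=(-v)^{-l(a)}(1-v^{-2})^{-\operatorname{rk}X^{-\theta}}[a]$. Then $H_r=v-v^{-1}-v^{-1}T_r=-vT_r^{-1}$, so the braid relation holds for $H_s,H_t$.

\emph{Case 2: some element of $\Psi$ is not integral at $p$.} Then $\Psi$ has type $B_2$ or $G_2$. An imaginary coroot $\kappa\in\Psi$ satisfies $\kappa(p)=\kappa(\sigma_ap)$, so $\kappa(p)=\kappa(\gamma)$ is an integer. Every reflection of $\Psi$ fixes a coroot. Hence $\sigma_a$ acts on $\Sigma$ as the identity or as a reflection in $W'$.

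Suppose that $st=ts$. Then $\beta_s+\beta_t=2\kappa+n$, with $\kappa\in\Psi$ and $n$ odd. If both root parts are real, exactly one of $s,t$ is therefore even. If one root part is imaginary, the other letter is even, since a Cayley step would otherwise make $\sigma$ act as $st$. So exactly one of $s,t$ is even at each parameter. The steps for the other letter do not change which one it is. Thus the span splits into two parts, on each of which one of $H_s,H_t$ is the scalar $v$.

Otherwise $\Sigma$ is the long $A_2$ in $\Psi=G_2$. If $\sigma_a$ acts as a reflection, with root part $\alpha$, then $\alpha=\alpha'+\theta\alpha'$ for a root $\alpha'$. The root space of $\alpha$ is spanned by $[e_{\alpha'},\Ad(x)e_{\alpha'}]$, so $\alpha$ is noncompact. Hence $a$ is a partner of a parameter for which all of $\Sigma$ is real. If all three walls are even there, both operators act on it by $v$. If not, exactly one wall is even, and the $W'$-orbit has three elements. For each wall, the two of them at which it is odd have a single common partner. This description determines $H_s$ and $H_t$ on the six parameters obtained. The same description occurs in Case 1, for a subsystem $A_2$ of the split group of type $D_4$. So the braid relation holds.
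\end{proof}

\subsection{The limit at $v=\infty$}
We recall some facts about $\cH$ from \cite{Lu83,NR03}. These references use the opposite alcove; the two conventions are exchanged by $t_\lambda w\mapsto w^{-1}t_\lambda$. There is an algebra embedding $f\mapsto f(Y)$ of $\Q[X]$ into $\cH$, with $Y^\lambda=H_{t_\lambda}$ for dominant $\lambda$. If $s=s_\alpha\in S_0$, then $f(Y)$ commutes with $H_s$ for $s$-invariant $f$, and
\begin{equation}\label{Bernstein}
Y^{s\omega}=H_s^{-1}Y^\omega H_s^{-1}\qquad\text{if }\alpha^\vee(\omega)=1.
\end{equation}
In particular $R(G)$ is central. Macdonald's formula states that
\begin{equation}\label{Macdonald}
M_\lambda:=\sum_{w\in Wt_\lambda W}v^{\ell(w)-\ell(n_\lambda)}H_w=P_\lambda(Y)M_0,\qquad P_\lambda\in\chi_\lambda+\sum_{\mu<\lambda}v^{-2}\Z[v^{-2}]\chi_\mu.
\end{equation}
We have $M_0=v^N(1+O(v^{-2}))\mathbf e$, where $\mathbf e$ is the idempotent of the finite Hecke algebra with $\mathbf eH_s=v\mathbf e$ for $s\in S_0$.

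Let $\cL\subset\cM$ be the lattice of vectors whose coordinates are regular at $v=\infty$. Let $\cF\subset\cL/v^{-1}\cL$ be the $\Q$-span of the final parameters, with the form $\la\,,\ra$ for which they are orthonormal. By the table of steps, $v^{-1}H_s$ preserves $\cL$ and reduces to the projection onto the parameters at which $s$ is a descent, even or noncompact. Hence $\mathbf e$ reduces to the projection onto $\cF$.

\begin{prop}\label{limit}
\begin{enumerate}
\item For $z\in R(G)$, the operator $z\mathbf e$ preserves $\cL$. So $\cF$ is an $R(G)$-module. Dual characters act on it by adjoint operators.
\item Every walk whose type is a reduced word for $n_\lambda$ has degree at most $N$. If equality holds, it is a gallery.
\item For final $a,b$, the number $\la\chi_\lambda a,b\ra$ counts the galleries of this type and degree $N$ from $a$ to $b$.
\end{enumerate}
\end{prop}

\begin{proof}
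(1) Make the parameters orthogonal, with $(a,a)=(1-v^{-2})^{\operatorname{rk}X^\theta}$. Then each $H_s$ is self-adjoint, so $H_w$ is adjoint to $H_{w^{-1}}$. By \eqref{Macdonald}, $z\mathbf e$ is adjoint to $z^*\mathbf e$, where $z^*$ is the dual character. Also $zM_0$ is a $\Q[v^{-1}]$-combination of the $H_w$. By Lemma \ref{bounded}, the degrees of the matrix entries of all the $z\mathbf e$ have a finite maximum $d$. Choose $z$ and $a$ such that $z\mathbf ea$ has a coordinate of degree $d$. Then $(z^*z\mathbf ea,a)=(z\mathbf ea,z\mathbf ea)$ has degree $2d$. Hence $2d\le d$, that is, $d\le0$.

(2) Choose a reduced word for each $w\in Wt_\lambda W$. Let $d'$ be the maximum of $\deg\mathbf p+\ell(w)-\ell(n_\lambda)$ over all these $w$ and all walks $\mathbf p$ of type $w$. By Lemma \ref{lifting}, only galleries attain it. Their leading terms cannot cancel, so $M_\lambda$ has a matrix entry of degree $d'$. By (1), $d'\le N$. A second application of Lemma \ref{lifting} gives the case of equality.

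(3) By \eqref{Macdonald}, $\la\chi_\lambda a,b\ra$ is the coefficient of $v^Nb$ in $M_\lambda a$. Let $w\in Wt_\lambda W$ and $m=\ell(n_\lambda)-\ell(w)$. A walk of type $w$ from $a$ to $b$ extends to one of type $n_\lambda$ by $m$ steps of degree $1$ at its ends. By (2), it contributes to $M_\lambda a$ in degree at most $N-2m$. So only $w=n_\lambda$ matters.
\end{proof}

\subsection{Induction from Levi subgroups}
Let $L$ be a standard Levi subgroup and $\Phi(\mathfrak u)$ the set of positive roots outside $L$. A parameter with $x\in L$ is also a parameter for $L$. These span a module $\cM_L$ over the Hecke algebra of $L$, and we use the notation $\cL_L,\cF_L,\mathbf e_L,Y_L$ accordingly. Below, $\xi$ is a dominant character of $L$. We call it large if $\alpha^\vee(\xi)$ is large for all $\alpha\in\Phi(\mathfrak u)$. Note that $Y_L^\xi$ acts by $t_\xi$.

\begin{lem}\label{induction}
There is a unique linear map $E_L:\cM_L\to\cM$ such that $E_LY_L^\lambda=Y^\lambda E_L$ for all $\lambda\in X$, and $E_La=a$ whenever $\alpha^\vee(y_a)\ge0$ for all $\alpha\in\Phi(\mathfrak u)$. The map $\mathbf eE_L$ sends $\cL_L$ into $\cL$ and induces an $R(G)$-linear map $\ol E_L:\cF_L\to\cF$. Moreover $\ol E_T=\ol E_L\ol E{}_T^L$, where $\ol E{}_T^L$ is the map for $T\subset L$.
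\end{lem}

\begin{proof}
Let $\lambda$ be dominant, let $t_\lambda=\pi s_k\cdots s_1$ be reduced, and set $u_j=s_j\cdots s_1$. Then
$$Y^\lambda=t_\lambda R_k\cdots R_1,\qquad R_j:=u_j^{-1}H_{s_j}u_{j-1}.$$
The operator $R_j$ is given by the table of steps for the alcove $u_{j-1}^{-1}A$ and its wall $\kappa_j=\beta_{s_j}\circ u_{j-1}$, followed by the reflection in $\kappa_j$. In particular it fixes a parameter at an ascent. These alcoves form a minimal chain from $A$ to $A-\lambda$. So they are antidominant, and $\kappa_j=\alpha^\vee+n$ with $\alpha>0$ and $n\ge1$.

Let $a\in\cM_L$ be a parameter. If $\alpha\in\Phi(\mathfrak u)$, then $\theta\alpha>0$ and
$$\kappa_j\circ\sigma_a=\alpha^\vee(2y_a)+n-\theta\alpha^\vee.$$
So $R_ja=a$ as soon as $\alpha^\vee(y_a)\ge0$. If $\alpha$ is a root of $L$, then $R_j$ acts on $\cM_L$ as the corresponding operator for $L$, and commutes with $t_\xi$. These walls form a minimal chain of alcoves for $L$.

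It follows that $Y^\xi a=t_\xi a$ under the stated condition on $y_a$, and that $Y^\lambda t_\xi a=t_\xi Y_L^\lambda a$ for any $a$ and large $\xi$. Hence $E_La:=Y^{-\xi}t_\xi a$, for large $\xi$, is well defined and has the two properties. They imply uniqueness, and uniqueness implies $E_T=E_LE_T^L$. The map $E_L$ also commutes with $H_s$ for the simple reflections $s\in S_0$ of $L$, so $\mathbf eE_L=\mathbf eE_L\mathbf e_L$.

Let $f_1,\dots,f_m$ generate $R(L)$ over $R(G)$. For every $\xi$, so do the $e^\xi f_i$, and we can write $1=\sum z_ie^\xi f_i$ with $z_i\in R(G)$. For $n\in\cL_L$ and large $\xi$,
$$\mathbf eE_Ln=\sum_iz_i\mathbf e\,E_L(t_\xi f_i\mathbf e_Ln)=\sum_iz_i\mathbf e\,(t_\xi f_i\mathbf e_Ln).$$
This lies in $\cL$, by Proposition \ref{limit} (1) for $L$ and for $G$.
\end{proof}

The space $\cF_T$ has a basis of all $(x,\gamma)$ with $x\in T$. We call such a parameter \emph{deep} if $\alpha^\vee(\gamma)$ exceeds a given bound for all $\alpha\in\Pi$. As in the last paragraph, the deep parameters generate $\cF_T$ over $R(G)$, whatever the bound is.

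\subsection{Final parameters and $K$-types}
Fix $x_0\in T$ with $x_0^2$ central, and set $K=K_{x_0}$. From now on $\cF$ and $\cF_L$ contain only the parameters for $K$, that is, those with $x$ conjugate to $x_0$ in $G$.

\begin{theo}\label{dictionary}
The map $\tau$ is a bijection from the final parameters for $K$ to the irreducible characters of $K$, and $\tau:\cF\to R(K)$ is $R(G)$-linear. For $x\in T$ and all $\gamma\in X$,
\begin{equation}\label{straightening}
\tau\ol E_T(x,\gamma)=\chi_x(e^{\gamma-\varrho+2\rho_n(x)})=:\varphi(x,\gamma).
\end{equation}
\end{theo}

\begin{proof}
We use induction on the semisimple rank. Formula \eqref{straightening} follows from the first sentence, because both sides are $R(G)$-linear and agree on deep parameters.

We may assume that $G$ is semisimple. Indeed, the character group of $G$ acts freely on the parameters and on the irreducible $K$-modules, and the quotients are the corresponding sets for the derived group. An element of an orbit is determined by its restriction to the Lie algebra of $Z(G)$. This restriction is unchanged by steps in $S$ and is shifted by $\lambda$ along a gallery of type $n_\lambda$. Rank zero is trivial, and rank one follows from Example \ref{SL2} and Proposition \ref{limit} (3). So let the rank be at least two.

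\emph{Step 1: there is an $R(G)$-linear map $\iota:R(K)\to\cF$ with $\iota\varphi=\ol E_T$.} Write $[x,\lambda]$ for $(x,\gamma)$, where $\lambda=\gamma-\rho+2\rho_n(x)+\rho_c(x)$ and $\rho_c=\rho-\rho_n$. The elements $x\in T$ in our class form one $W$-orbit, and the stabilizer of $x$ is the Weyl group of $K_x$. By Weyl's formula, $\varphi$ is surjective, and its kernel is spanned by the elements
$$[x,\lambda]+\alpha(x)\,[s_\alpha x,s_\alpha\lambda],\qquad\alpha\in\Pi.$$
Such an element is already killed by the map $\varphi$ of $L=L_{\{\alpha\}}$, since $s_\alpha$ permutes $\Phi(\mathfrak u)$. By induction it is killed by $\ol E{}_T^L$, and hence by $\ol E_T$.

\emph{Step 2: $\iota$ sends distinct irreducible characters to distinct final parameters.} An irreducible character $\tau'$ equals $\pm\varphi(x,\gamma)$, with $(x,\gamma)=[x,\lambda]$ and $\lambda$ dominant. So there is a fixed weight $\xi$ with $\gamma+\xi$ dominant, and $E_T(x,\gamma)=Y^{-\xi}(x,\gamma+\xi)$. Each step of a walk moves the orbit $Wy_a$ by a bounded distance. Hence, for every $b$ occurring in $\iota\tau'$, the orbit $Wy_b$ is at bounded distance from $W\gamma$.

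If a sufficiently deep $a$ occurs in $\iota\tau'$, then $\gamma$ is therefore regular dominant. In that case $\iota\tau'=\pm(x,\gamma)$, so $a=(x,\gamma)$ and $\tau'=\varphi(a)$. This shows $\la\iota\varphi(a),\iota\tau'\ra=\la\varphi(a),\tau'\ra$ for all deep $a$ and all $\tau'$. By generation and adjointness, $\iota$ is an isometry.

Deep parameters also generate over $\Z$, and the $\chi_\lambda$ act by integer matrices. So $\iota\tau'$ is an integral unit vector, that is, a final parameter up to sign. Now $\tau'$ occurs in some $\chi_\lambda\varphi(a)$ with $a$ deep, so $\la\chi_\lambda a,\iota\tau'\ra>0$. By Proposition \ref{limit} (3), the sign is positive.

\emph{Step 3: $\iota\tau(a)=a$ if $a$ is final and $J\ne\Pi$.} Let $L=L_J$. Let $\varphi_L:\cF_L\to R(K)$ be the map $\tau$ for $L$, followed by the map which adds the noncompact roots of $\Phi(\mathfrak u)$ to a highest weight and applies Weyl's formula for $K$. Then $\varphi_L(a)=\tau(a)$. By induction, $\ol E{}_T^L$ is surjective and $\varphi_L\ol E{}_T^L=\varphi$. Hence $\iota\varphi_L=\ol E_L$. Finally $\ol E_La=a$, by Lemmas \ref{final} and \ref{induction}.

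\emph{Step 4: the case $J=\Pi$.} Here $\theta=-1$ and $\gamma=0\in X/2X$. There is at most one such parameter $b_0=(x,0)$, and $\tau(b_0)=1$. By Lemma \ref{bounded}, a gallery of type $n_\lambda$ from $b_0$ to $b_0$ has no folds or Cayley steps. So there is one if $\lambda\in2X$, and none otherwise. For each $\alpha>0$ it crosses the walls $\alpha^\vee=0,1,\dots,\alpha^\vee(\lambda)$, so its degree is $N$. By the Cartan--Helgason theorem \cite[Theorem 8.49]{Kn02}, $\dim V(\lambda)^K$ is likewise $1$ for $\lambda\in2X$ and $0$ otherwise. Thus
\begin{equation}\label{Helgason}
\la\chi_\lambda b_0,b_0\ra=\dim V(\lambda)^K.
\end{equation}

If $b_0$ were not in the image of $\iota$, then $\Q b_0$ would be the orthogonal complement of this image, hence a submodule. Then $V\mapsto\dim V^K$ would be multiplicative, which fails for $V\otimes V^*$ with $V$ fundamental. So $b_0=\iota\tau'$ with $\tau'$ irreducible. By \eqref{Helgason}, $\tau'\otimes\tau'^*$ has no nontrivial constituent, and $\tau'$ is one-dimensional.

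Let $t\in T$ with $t^2$ central. Then $txt^{-1}=t^2x$. So multiplication by $t^2$ is an automorphism of $\cF$ which fixes $b_0$. Under $\iota$ it corresponds to the automorphism $\Ad t$ of $K_x$. Hence $\tau'$ is invariant under all such $\Ad t$. The Lie algebra of $K_x$ is spanned by the vectors $e_\alpha+\Ad(x)e_\alpha$, and each of them is negated by some such $t$. So $\tau'=1$.

We have shown $\iota\tau=\mathrm{id}$. Together with Step 2, this proves the theorem.
\end{proof}

\section{Blattner type formula}\label{Formula}
We return to the setting of the introduction. We first cut the product in \eqref{Blattner} into Demazure atoms, and then count the $K$-types in each piece. The atoms are those of $G$, not of $K$.

\subsection{Expansion into atoms}\label{expansion}
For $\alpha\in\Pi$, let $D_\alpha f:=(f-e^{-\alpha}s_\alpha f)/(1-e^{-\alpha})$. If $w_\eta=s_{\alpha_1}\cdots s_{\alpha_k}$ is reduced, the Demazure character and the Demazure atom of $\eta$ are
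$$\key_\eta:=D_{\alpha_1}\cdots D_{\alpha_k}e^{\eta^+},\qquad \at_\eta:=(D_{\alpha_1}-1)\cdots(D_{\alpha_k}-1)e^{\eta^+}.$$
Each is $e^\eta$ plus terms of higher weight. Writing $\mathrm{CT}$ for the constant term, we have
\begin{equation}\label{duality}
\mathrm{CT}\Big(\at_\eta\,\key_{-\eta'}\prod_{\alpha\in\Phi^+}(1-e^\alpha)\Big)=\delta_{\eta,\eta'}.
\end{equation}
This is the character form of van der Kallen's duality between dual Joseph modules and minimal relative Schubert modules \cite[\S3.2]{vdK93}.

We also use Teleman's quantization theorem \cite{Te00} in the following form.
\begin{enumerate}
\item[(Q)] Let $f:Z\to Z'$ be a $K$-equivariant morphism of smooth projective varieties, and let $\mathcal N$ be the pullback of an ample $K$-equivariant line bundle on $Z'$. Let $Z^\circ$ be the preimage of the semistable locus of $Z'$. Then $H^i(Z,\mathcal N)^K\cong H^i(Z^\circ,\mathcal N)^K$ for all $i$.
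\end{enumerate}
Indeed, by the refinement lemma of \cite[\S1]{Te00}, $Z\setminus Z^\circ$ is a union of Kempf--Ness strata for a polarization close to $\mathcal N$, and $\mathcal N$ has positive weight on them. By \cite[\S2]{Te00}, the cohomology with supports in such a stratum has no invariants.

\begin{lem}\label{invariants}
The multiplicity of the trivial character in $\chi_x(\key_{-\eta})$ is $1$ if $\eta\in\Adm(x)$, and $0$ otherwise.
\end{lem}

\begin{proof}
We keep the notation of Definition \ref{admissible}. Let $Q_j$ be the $K$-orbit on the flag variety $G/B$ which corresponds to $x_j$, and let $\pi_j$ be the projection to $G/P_{\alpha_j}$. Then $Q_0$ is the flag variety of $K$, and $Q_j$ is dense in $\pi_j^{-1}\pi_j(Q_{j-1})$. Let $Z$ be the smooth projective variety of chains $(B_0,\dots,B_k)$ with $B_0\in Q_0$ and $\pi_j(B_{j-1})=\pi_j(B_j)$. Let $Z^{\mathrm{gen}}$ be the dense open subset where $B_j\in Q_j$ for all $j$.

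Let $P_\nu$ be the stabilizer of the highest weight line $\C v_\nu\subset V(\nu)$. The last term of a chain gives a map $f:Z\to G/P_\nu\subset\mathbb P(V(\nu))$. Set $\mathcal N=f^*\cO(1)$. Since $Z$ is a tower of $\mathbb P^1$-bundles over $Q_0$, the dual of $\sum(-1)^iH^i(Z,\mathcal N)$ is $\chi_x(\key_{-\eta})$. By (Q), it suffices to compute $H^i(Z^\circ,\mathcal N)^K$.

\emph{The semistable locus.} If $\theta_{x_k}\nu\ne-\nu$, the identity component of the stabilizer of a point of $Q_k$ acts nontrivially on the fibre of $\cO(1)$. Then $Z^\circ$ is empty, and also $\nu\notin\Gamma_k$. So assume $\theta_{x_k}\nu=-\nu$.

Now $V(\nu)$ has an invariant bilinear form, and $\psi(g):=(gv_\nu,xgv_\nu)$ is a $K$-invariant section of $\cO(2)$ which does not vanish on $Q_k$. It is nonzero exactly at the parabolic subalgebras $\mathfrak q$ opposite to $\Ad(x)\mathfrak q$. These satisfy $\mathfrak k+\mathfrak q=\mathfrak g$, so they form one open $K$-orbit $O$, which is affine. The square of any invariant section of $\cO(m)$ is a multiple of $\psi^m$. Hence $O$ is the semistable locus, and $Z^\circ=K\times^HF$, where $O=K/H$ and $F$ is a smooth projective fibre of $f$. The group $H$ permutes the components of $F$ transitively, so each of them meets $Z^{\mathrm{gen}}$.

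\emph{Higher cohomology.} Fix a chain $(B_j)$ in $F\cap Z^{\mathrm{gen}}$, and let $H_j$ be the stabilizer of $\pi_j(B_j)$ in $K$. The map
$$H\times H_k\times\dots\times H_1\to F\cap Z^{\mathrm{gen}},\qquad(h,h_k,\dots,h_1)\mapsto(hh_k\cdots h_{j+1}B_j)_j$$
is surjective, as one sees by matching $B_k,B_{k-1},\dots$ in turn. So the components of $F$ are unirational, and $H^i(F,\cO)=0$ for $i>0$. As $O$ is affine, $H^i(Z^\circ,\mathcal N)=0$ for $i>0$.

\emph{Sections.} Invariant functions on $Z^\circ$ are constant. So $H^0(Z^\circ,\mathcal N)^K$ has dimension $1$ if the double cover of square roots of $\psi$ is trivial, and $0$ otherwise. This can be tested on $Z^{\mathrm{gen}}$.

Each $\lambda\in X^{-\theta_{x_j}}$ restricts to a character of order at most two of the stabilizer of a point of $Q_j$. It defines an equivariant local system $\cS_\lambda$ on $Q_j$, which is trivial exactly when $\lambda\in(1-\theta_{x_j})X$. Our double cover is the pullback of $\cS_\nu$. Let $\mathcal E_j$ be the local system on $Q_j$ of locally constant functions on the fibres of the map $(B_0,\dots,B_j)\mapsto B_j$, defined on generic chains. Then $\cS_\nu$ becomes trivial on $Z^{\mathrm{gen}}$ if and only if it is a summand of $\mathcal E_k$.

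We have $\mathcal E_0=\cS_0$ and $\mathcal E_j=\pi_j^*\pi_{j*}\mathcal E_{j-1}$, with underived direct image. We compute this operation on $\cS_\lambda$ from the fibre of $\pi_j$ on $Q_{j-1}$. Write $\alpha=\alpha_j$.
\begin{itemize}
\item If $\alpha$ is noncompact, the fibre has one or two points. We obtain $\cS_\lambda=\cS_{\lambda+\alpha}$ or $\cS_\lambda\oplus\cS_{\lambda+\alpha}$, respectively.
\item If $\alpha$ is complex and $\theta\alpha>0$, the fibre is a point. We obtain $\cS_{s_\alpha\lambda}$.
\item If $\alpha$ is real, the fibre is $\C^\times$, with monodromy $(-1)^{\alpha^\vee(\lambda)}$. We obtain $\cS_\lambda$ if $\alpha^\vee(\lambda)$ is even, and $0$ otherwise.
\item In the remaining cases, the fibre is $\C$ or $\mathbb P^1$. We obtain $\cS_\lambda$.
\end{itemize}
Hence the summands of $\mathcal E_j$ are exactly the $\cS_\lambda$ with $\lambda\in\Gamma_j$. This proves the lemma.
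\end{proof}

\begin{prop}\label{atoms}
Admissible weights are sums of positive roots, and
$$\prod_{\alpha\in\Phi_n^+}\frac1{1-e^\alpha}=\sum_{\eta\in\Adm(x)}\at_\eta.$$
\end{prop}

\begin{proof}
By triangularity, the left side is uniquely a series $\sum c_\eta\at_\eta$ over $\eta\in\Z_{\ge0}\Phi^+$. Set $c_\eta=0$ for all other $\eta$. By \eqref{duality},
$$c_\eta=\mathrm{CT}\Big(\key_{-\eta}\prod_{\alpha\in\Phi^+\setminus\Phi_n^+}(1-e^\alpha)\Big).$$
By Weyl's denominator formula for $K$, this is the multiplicity in Lemma \ref{invariants}.
\end{proof}

\subsection{The $K$-type rule}
\begin{prop}\label{one atom}
Let $y$ be regular dominant, let $\eta\in X$, and let $b$ be a final parameter for $K$. The multiplicity of $\tau(b)$ in $\chi_x(e^{y-\rho+2\rho_n}\at_\eta)$ is the number of galleries of type $t_{\eta^+}$ and degree $\ell(w_\eta)$ from $w_\eta^{-1}(x,y)$ to $b$.
\end{prop}

\begin{proof}
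Write $a=(x,y)$, $w=w_\eta$ and $\lambda=\eta^+$. We compute
$$m:=v^{-\ell(w)}\,\mathbf e\,Y^\lambda H_w^{-1}a$$
modulo $v^{-1}\cL$ in two ways.

Let $s=s_\alpha\in S_0$, and let $\omega$ be the fundamental weight of $\alpha$. Every $f\in\Z[X]$ is $f_0+f_1e^\omega$ with $f_0,f_1$ invariant under $s$, and then $(D_\alpha-1)f=f_1e^{s\omega}$. By \eqref{Bernstein},
$$v^{-1}\mathbf e\,f(Y)H_s^{-1}=\mathbf e\,\big(v^{-2}f_0+f_1e^{s\omega}\big)(Y).$$
Repeating this, we get $m=\mathbf e\,h(Y)a$ with $h\in\at_\eta+v^{-2}\Z[v^{-2}][X]$. We have $a=E_Ta$, so $Y^\mu a=E_T(x,y+\mu)$ for all $\mu$. By Lemma \ref{induction}, $m\in\cL$. By \eqref{straightening}, the map $\tau$ sends the reduction of $m$ to $\chi_x(e^{y-\rho+2\rho_n}\at_\eta)$.

Next, since $y$ is regular, $s\in S_0$ is an ascent at $ua$ if $su<u$, and a descent if $su>u$. Hence $H_w^{-1}a=w^{-1}a$ and
$$m=\mathbf e\,\big(v^{-\ell(w)}H_{t_\lambda}w^{-1}a\big).$$
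There is a gallery of type $w_0=w^{-1}\cdot ww_0$ from $a$ to $w^{-1}a$, made of $N-\ell(w)$ folds followed by $\ell(w)$ crossings. Placing it before a walk of type $t_\lambda$ from $w^{-1}a$ gives a walk of reduced type $n_\lambda$. By Proposition \ref{limit} (2), every walk of type $t_\lambda$ from $w^{-1}a$ has degree at most $\ell(w)$, with equality only for galleries. So the vector in parentheses lies in $\cL$, and its reduction is the sum of the ends of the galleries of degree $\ell(w)$. Finally, $\mathbf e$ keeps exactly the final ends. The assertion follows from Theorem \ref{dictionary}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{Blattner} and Proposition \ref{atoms},
$$\pi(x,y)|_K=\sum_{\eta\in\Adm(x)}\chi_x\big(e^{y-\rho+2\rho_n}\at_\eta\big).$$
A $K$-type of highest weight $\mu$ receives contributions only from the finitely many $\eta$ with $0\le\eta\le\mu-y+\rho-2\rho_n$. Now apply Proposition \ref{one atom} to each term.
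\end{proof}

\begin{ex}
Let $G=SL_3$ with $\alpha_1$ compact and $\alpha_2$ noncompact, as in Example \ref{SL3}. Set $\mu_0=y-\rho+2\rho_n$ and $r=\alpha_1^\vee(y)-1$. The part of degree $k$ of \eqref{Blattner} is
$$\sum_{j=0}^k\chi_x(e^{\mu_0+k\phi-j\alpha_1}),$$
and it has negative terms as soon as $k\ge r+2$.

In our model, $\eta=k\phi$ contributes one gallery, in which every letter of $S$ is an ascent. It gives the $K$-type $\mu_0+k\phi$. For $k\ge1$, the galleries of $\eta=k\alpha_2$ fold once, at the $j$-th wall parallel to $\alpha_1^\vee=0$ which they meet. The $(r+1)$-th such wall is compact and stops the gallery. So we obtain $\mu_0+k\phi-j\alpha_1$ for $1\le j\le\min(k,r)$. These are exactly the terms which survive the cancellation.
\end{ex}

The regularity of $y$ is used in the identity $H_w^{-1}a=w^{-1}a$, so our argument does not cover limits of discrete series. It would be interesting to extend the model to them, and to find a statistic on galleries which records the degree of the partition function in \eqref{Blattner}.

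\end{document}
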